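\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\Call}{\textsc{Call}}
\newcommand{\Cover}{\textsc{Cover}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{On the Optimality of Recomputation for Dynamic Graph Problems in Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tight lower bounds for dynamic graph problems rest on conjectures that fix the
exact exponent of some problem, and several such conjectures were refuted in
2026. We ask whether tight bounds can follow from a conjecture that fixes no
exponent, such as $\mathsf{FPT}\neq\mathsf{W}[1]$. The answer is yes for data
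structures of almost linear size. Assuming only that logarithmic space is not
contained in any fixed polynomial randomized time, and allowing any polynomial
preprocessing time, we show that:
\begin{itemize}
\item No incremental or decremental algorithm maintains the ordered
  depth-first search tree of a directed graph in space $m^{1+o(1)}$ and
  amortized time $O(m^{1-\eps})$.
\item No incremental or decremental algorithm maintains bisimilarity within
  these bounds.
\item No fully dynamic algorithm maintains the $3$-core within these bounds.
\end{itemize}
All three bounds match recomputation from scratch. They are the endpoint of a
trade-off: saving a factor $m^{\eps}$ in time costs a factor $m^{\Omega(\eps)}$
in space. We also show, without any conjecture, that truly subquadratic total
time for any of these problems would give a truly sublinear fully dynamic
algorithm for every problem solvable in almost linear time.
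\end{abstract}

\section{Introduction}
For many dynamic graph problems, the best known way to handle an update is
essentially to solve the problem again. Conditional lower bounds explain this
by turning a faster dynamic algorithm into a faster algorithm for 3SUM, APSP,
CNF-SAT or online matrix-vector multiplication \cite{Pat10,AV14,HKNS15,KPP16,Dah16}.
The conjectures behind these bounds are \emph{fine-grained}: each says that one
particular exponent is optimal, so any polynomial improvement refutes it. This
has now happened to 3SUM and APSP \cite{AV26}, and the strong exponential time
hypothesis (SETH) fell together with ETH (see \cite{MIT26}). As Ko \cite{Ko26}
points out, the affected reductions remain correct but no longer prove hardness.
The known unconditional lower bounds are only polylogarithmic.

Bhattacharya, Nanongkai and Saranurak \cite{BNS20} drew attention to the
dependence on fine-grained conjectures and started a coarse-grained theory. Its
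hypotheses concern dynamic complexity classes, and its conclusions rule out
polylogarithmic update time. This leaves the following question. \emph{Can
recomputation be proved optimal for a natural dynamic problem from a standard
assumption that makes no claim about any particular exponent?} We answer it for
algorithms that use almost linear space, as recomputation itself does.

\subsection{Difficulties of weak assumptions}
In the usual reduction, a graph of size $m$ tests about $m$ candidate solutions
at once, and the remaining choices are enumerated in phases. Update time
$m^{1-\eps}$ then saves a factor $m^\eps$. This lowers the exponent of
exhaustive search by a constant fraction, which contradicts only a fine-grained
conjecture.

To save more, one has to apply the algorithm to itself. Arguments of this kind
were given for circuit satisfiability by Paturi and Pudl\'ak \cite{PP10},
Salamon and Wehar \cite{SW22} and Williams \cite{Wil24}. The last two are the
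closest to our work. They show that a \emph{nearly linear} algorithm for
circuits with logarithmically many inputs would imply subexponential algorithms
for satisfiability. Three things stand between these results and a tight
dynamic bound.
\begin{enumerate}
\item Each round of self-application makes the instance as large as the running
  time of the previous round. A small polynomial saving is therefore never
  amplified beyond a constant factor in the exponent.
\item The algorithm is fed back as a Boolean circuit. No nearly linear
  simulation of the word RAM by ordinary circuits is known.
\item An amortized algorithm may be slow on exactly the operations that we feed
  back. In the partially dynamic case we cannot even undo an update.
\end{enumerate}

\subsection{A conjecture without exponents}
Following Abboud, Vassilevska Williams and Yu \cite{AVY15}, we assume only that
one of several hypotheses is true.

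\begin{conjecture}\label{conj}
For bounded-error randomized algorithms on the word RAM, at least one of the
following holds:
\begin{enumerate}
\item For every $a$ there is a $k$ such that $k$-Clique on $n$-vertex graphs
  cannot be decided in time $O(n^a)$.
\item For some $\delta>0$ and some polynomial $p$, satisfiability of Boolean
  circuits with $s$ inputs and $p(s)$ gates cannot be decided in time
  $O(2^{\delta s})$.
\item For every $a$ there is a language in logarithmic space that cannot be
  decided in time $O(n^a)$.
\end{enumerate}
\end{conjecture}

The first item is $\mathsf{FPT}\neq\mathsf{W}[1]$, in the form where the
algorithm may be randomized and may depend on $k$. It implies the third item,
since $k$-Clique is in logarithmic space for each fixed $k$. The refutation of
ETH is not known to affect $\mathsf{FPT}\neq\mathsf{W}[1]$, which is now being
used as a replacement for it \cite{Mol26,KPS26}.

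\subsection{Our results}
We study three classic problems that have nearly linear static algorithms.
Throughout, $m$ bounds the number of vertices and edges. The lower bounds hold
for randomized algorithms against an oblivious adversary. We are not aware of
an earlier tight dynamic lower bound under a conjecture of this kind.

\subparagraph*{Ordered depth-first search}
We are given a directed graph with a root and a fixed order on the vertices.
The search always moves to the first unvisited out-neighbour, and a query asks
for the parent of a vertex in the resulting tree. Reif \cite{Rei85} showed that
the static problem is $\mathsf{P}$-complete. Miltersen et al.\ \cite{MSVT94}
used completeness to give evidence against polylogarithmic update time. In
undirected graphs, \emph{some} depth-first search tree can be maintained faster
than by recomputation \cite{BCCK16}. For the ordered tree we show the following.

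\begin{theorem}\label{thm:dfs}
Assume Conjecture~\ref{conj}. For every $c$ there is a $\kappa>0$ such that the
following holds for all $0<\eps\le1$. No incremental or decremental algorithm
for ordered depth-first search has preprocessing time $O(m^c)$, space
$O(m^{1+\kappa\eps})$ and amortized time $O(m^{1-\eps})$ per operation.
\end{theorem}

In particular, an algorithm with polynomial preprocessing and space
$m^{1+o(1)}$ cannot have truly sublinear amortized time. Recomputation takes
$O(m)$ time and space.

\subparagraph*{Bisimulation}
Here the edges of a directed graph carry labels from $\{0,1\}$, and a query asks
whether two vertices are bisimilar. The static problem is solved in time
$O(m\log m)$ by partition refinement \cite{PT87} and is $\mathsf{P}$-complete
\cite{BGS92}. Incremental algorithms have been proposed \cite{Sah07}, but as
far as we know none has a truly sublinear guarantee.

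\begin{theorem}\label{thm:bisim}
The statement of Theorem~\ref{thm:dfs} also holds for incremental and
decremental bisimulation.
\end{theorem}

\subparagraph*{Cores}
The $3$-core of an undirected graph is its largest subgraph of minimum degree
at least $3$. It can be found in linear time by peeling, and membership in it
is $\mathsf{P}$-complete \cite{AM84}. Couto and Fernandes \cite{CF25} and
Majewski and Pilipczuk \cite{MP26} derived lower bounds for dynamic cores and
degeneracy from SETH, by way of dynamic circuit evaluation. Their arguments do
not restrict the space, but they need a fine-grained conjecture.

\begin{theorem}\label{thm:core}
The statement of Theorem~\ref{thm:dfs} also holds for fully dynamic algorithms
that maintain whether a given vertex is in the $3$-core.
\end{theorem}

\subparagraph*{Completeness}
The same reductions show that these problems are the hardest to maintain among
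all problems with almost linear static algorithms. This needs no conjecture and
no bound on the space.

\begin{theorem}\label{thm:complete}
Let $0<\eps\le1$. Suppose that one of the problems of
Theorems~\ref{thm:dfs}--\ref{thm:core} has an algorithm that handles $O(m)$
operations in expected total time $O(m^{2-\eps})$, preprocessing included. Let
$F$ map an array of $n$ words to $O(\log n)$ bits and be computable in
randomized time $n^{1+o(1)}$. Then, after $n^{2-\eps+o(1)}$ expected
preprocessing time, $F$ can be maintained under arbitrary changes of array
entries in expected amortized time $n^{1-\eps+o(1)}$.
\end{theorem}

For example, $F$ can be the value of a maximum flow with polynomially bounded
capacities \cite{CKL22}.

\subsection{A note on the techniques and their limits}
Our starting point is Dahlgaard's method for amortized partially dynamic bounds
\cite{Dah16}. A finished phase is not undone. It is made irrelevant by a
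further update of the permitted type, so one instance can answer a long
sequence of unrelated questions. We use this to ask so many \emph{random}
questions that the amortized credit of the algorithm is spread thin. A copy of
its memory taken at a random moment then answers half of all questions quickly,
and can be reused by rolling back. Credit and rollback were combined earlier in
\cite{KPP16} and in the node-insertion bound of \cite{Dah16}. We show that
logarithmically many such copies give a worst-case bound, and that they can be
found using the very speed-up that they provide. This removes the third
obstacle.

For the second obstacle we use circuits with cycles. Heath, Kolesnikov and
Ostrovsky \cite{HKO23} and Heath \cite{Hea23} discovered that these simulate a
RAM with polylogarithmic overhead. We prove the version we need, along their
lines, in Section~\ref{sec:ram}. The first obstacle then disappears, because
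the next instance only has to be as large as the \emph{memory} of the algorithm.
Each round gains a factor of about $m^{\eps/2}$ while the instance barely grows.

The method has two limits. It gives nothing for algorithms with arbitrary
polynomial space. It also needs a problem that can evaluate circuits, so we
claim nothing for reachability or matching.

\section{Preliminaries}

\subparagraph*{Notation}
We write $[n]=\{0,\ldots,n-1\}$. Logarithms are binary, and $\Ot$ hides
polylogarithmic factors.

\subparagraph*{Machines and dynamic algorithms}
We use the word RAM with words of logarithmic length $w$, a constant number of
registers, and memory that is initially zero. An instruction accesses at most
one cell, and its effect is computed by a Boolean circuit that can be built in
time polynomial in $w$. A randomized program may also draw a random word.
\emph{Space} is the number of nonzero cells.

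A dynamic algorithm has \emph{parameters} $(c,\sigma,\eps)$ if it satisfies the
following.
\begin{itemize}
\item It preprocesses the initial graph in expected time $O(m^c)$, and from
  then on it always uses space $O(m^{1+\sigma})$.
\item On every fixed sequence of $O(m)$ updates and queries, its expected total
  time is $O(m^{2-\eps})$ and each answer is correct with probability at least
  $2/3$.
\end{itemize}
If an algorithm starts from the empty graph, we count the insertion of the
initial edges as preprocessing. Isolated vertices can be added to make $m$
larger.

\subparagraph*{Cyclic circuits}
From now on ``circuit'' has the following meaning. Ordinary circuits are called
Boolean circuits.

\begin{definition}
A \emph{circuit} with variables $1,\ldots,k$ has two \emph{source} gates
$(i,0)$ and $(i,1)$ for each variable $i$. Every other gate is an AND or an OR
of two gates, and cycles are allowed. One gate is the output. On input
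$x\in\{0,1\}^k$, the gates that \emph{fire} form the smallest set that contains
every source $(i,x_i)$, every OR gate with a predecessor in the set, and every
AND gate with both predecessors in the set.
\end{definition}

Constants are supplied by an extra variable that never changes. At linear cost
we can put a circuit in \emph{wired form}, in which fan-out is made explicit.
Each source, AND gate and OR gate then has one outgoing wire. A \emph{splitter}
has one incoming and two outgoing wires, and it fires when its incoming wire
does. A wire fires when its tail does. Some wires have no head, and the output
is one of these.

\begin{definition}\label{def:sim}
A dynamic problem \emph{simulates circuits} if the following holds. Given a
circuit of size $n$ and budgets $p_1,\ldots,p_k$, put $P=n+\sum_i p_i$. In time
$\Ot(P)$ we can build an instance that represents the input $x=0^k$, such that:
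\begin{itemize}
\item The $j$th flip of $x_i$, for $j\le p_i$, is carried out by $O(1)$ updates
  that depend only on $i$ and $j$ and are listed in advance.
\item At any time, one query tells whether the output fires.
\item The instance always has $O(P)$ vertices and edges.
\end{itemize}
\end{definition}

Sections~\ref{sec:dfs}--\ref{sec:core} show that our problems simulate circuits.
Section~\ref{sec:main} derives all four theorems from this property.

\section{Ordered depth-first search}\label{sec:dfs}
We describe the graph by giving each vertex an ordered list of out-neighbours.
To obtain a single vertex order, subdivide each list entry by a vertex of its
own, and order these vertices as in the list. The search then behaves as it
does on the lists.

Take a circuit in wired form with output wire $o$, and consider the following
recursive procedure $\Call(e)$ for a wire $e$. If $e=o$, it stops the whole
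computation. Otherwise it acts on the head of $e$, if there is one, and returns:
\begin{itemize}
\item At a splitter, it calls the two outgoing wires in turn.
\item At an OR gate, it calls the outgoing wire if $e$ is the first incoming
  wire to be called.
\item At an AND gate, it calls the outgoing wire if $e$ is the second incoming
  wire to be called.
\end{itemize}
The main program calls the wire of the source $(i,x_i)$ for $i=1,\ldots,k$. By
induction on time, each wire is called at most once and every called wire
fires. If the program ends without calling $o$, then the called wires are
closed under the firing rules. Hence $o$ is called if and only if it fires.

The graph has vertices $c_e$ and $r_e$ for each wire $e$, standing for its call
and its return. It also has vertices $v_0,\ldots,v_k$ and $z$, and the root is
$v_0$. The lists are as follows.
\begin{itemize}
\item The list of $v_{i-1}$ starts with $c_e$, where $e$ leaves the source
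  $(i,x_i)$. For both source wires $e$ of variable $i$, the list of $r_e$ is
  $(v_i)$.
\item The lists of $v_k$ and $c_o$ are $(z)$. For every other wire $e$ without
  a head, the list of $c_e$ is $(r_e)$.
\item A splitter with incoming wire $a$ and outgoing wires $f,f'$ has the lists
  $c_a\colon(c_f)$, \ $r_f\colon(c_{f'})$ and $r_{f'}\colon(r_a)$.
\item A gate with incoming wires $a,b$ and outgoing wire $f$ has four private
  vertices $p,q,p',q'$ and the lists below.
\end{itemize}
\[
\begin{array}{l|ccccccc}
 & c_a & c_b & p & q & p' & q' & r_f\\ \hline
\text{OR} & (p,r_a) & (q,r_b) & (q,c_f) & (p,p') & (q',r_b) & (p',c_f) & (q',r_a)\\
\text{AND} & (p,p') & (q,c_f) & (q,r_b) & (p,r_a) & (q',r_b) & (p',c_f) & (q',r_a)
\end{array}
\]

\begin{lemma}\label{lem:dfs}
The parent of $z$ is $c_o$ if the output fires, and it is $v_k$ otherwise.
\end{lemma}
\begin{proof}
We show by induction on time that, until it reaches $z$, the search follows the
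procedure without backtracking. It enters $c_e$ when $e$ is called and $r_e$
when that call returns. Each call and each return happens at most once, so
these vertices are unvisited when they are needed. The claim is immediate
except at AND and OR gates.

Consider an OR gate. If $a$ is called first, the search takes the path
$c_a,p,q,p',q',c_f$. When it later reaches $r_f$, the vertex $q'$ is already
visited, so it moves to $r_a$. If $b$ is called first, the search takes
$c_b,q,p,c_f$, and it later returns along $r_f,q',p',r_b$. The wire that is
called second finds $p$ and $q$ visited and moves directly to its own return
vertex.

Consider an AND gate. The wire that is called first returns at once, along
$c_a,p,q,r_a$ or $c_b,q,p,r_b$. If $a$ is second, the search takes
$c_a,p',q',c_f$ and later $r_f,r_a$. If $b$ is second, it takes $c_b,c_f$ and
later $r_f,q',p',r_b$.

Thus the search reaches $z$ from $c_o$ if $o$ is called, and from $v_k$
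otherwise.
\end{proof}

It remains to flip variables. We give $v_{i-1}$ the entries
$e_0,\ldots,e_{p_i}$, where $e_j$ leads to the call vertex of the source
$(i,j\bmod2)$. Each entry has its own subdividing vertex.
\begin{enumerate}
\item In the incremental case, entries of higher index come first in the order.
  Initially $v_{i-1}$ has an edge only to $e_0$, and the $j$th flip inserts the
  edge to $e_j$. This is a shortcut in the sense of \cite{Dah16}: the older
  entries stay in the graph, but they are not examined before $z$ is reached.
\item In the decremental case, entries of lower index come first and all the
  edges are present initially. The $j$th flip deletes the edge to $e_{j-1}$.
\end{enumerate}
By Lemma~\ref{lem:dfs}, both versions of the problem simulate circuits.

\section{Bisimulation}\label{sec:bisim}
A symmetric relation $R$ on the vertices is a \emph{bisimulation} if, whenever
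$uRv$, every edge from $u$ to some $u'$ is matched by an edge with the same
label from $v$ to some $v'$ with $u'Rv'$. We write $u\sim v$ if some
bisimulation relates $u$ and $v$. The relation $\sim$ is itself a bisimulation.

The gate gadgets are the standard ones from $\mathsf{P}$-completeness
\cite{BGS92}. Create two vertices $g,\bar g$ for each gate $g$. Create also a
path $d_1\leftarrow d_2\leftarrow\cdots$ on $\max_i p_i+1$ vertices, with label
$0$. Its vertices are pairwise non-bisimilar, since their longest outgoing
paths have different lengths. For a gate $g$ with predecessors $a$ and $b$, add
the following.
\begin{itemize}
\item If $g$ is an OR gate, add $g\xrightarrow{0}a$, $g\xrightarrow{1}b$,
  $\bar g\xrightarrow{0}\bar a$ and $\bar g\xrightarrow{1}\bar b$.
\item If $g$ is an AND gate, add four private vertices $[u,v]$ for
  $u\in\{a,\bar a\}$ and $v\in\{b,\bar b\}$, with edges $[u,v]\xrightarrow{0}u$
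  and $[u,v]\xrightarrow{1}v$. Add edges with label $0$ from $g$ to $[a,b]$ and
  $[\bar a,\bar b]$, and from $\bar g$ to $[a,\bar b]$ and $[\bar a,b]$.
\end{itemize}
The two vertices of a source $g$ have edges only into the path, all with label
$0$. In the incremental case they start with no edges, and we proceed as
follows.
\begin{enumerate}
\item To switch $g$ on for the $j$th time, insert the edge from $g$ to $d_j$.
\item To switch it off again, insert the edge from $\bar g$ to $d_j$.
\end{enumerate}
In the decremental case, both vertices of a source of variable $i$ start with
edges to $d_1,\ldots,d_{p_i+1}$. The two steps then delete the edge from
$\bar g$ to $d_j$ and the edge from $g$ to $d_j$, respectively. In the initial
instance each source $(i,0)$ has been switched on once. A flip switches one
source off and the other on.

\begin{lemma}\label{lem:bisim}
A gate $g$ fires if and only if $g\not\sim\bar g$.
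\end{lemma}
\begin{proof}
Suppose that $g$ fires. We use induction on the order of firing. If $g$ is a
source,then $g$ has an edge to some $d_j$ that $\bar g$ cannot match. If $g$ is an OR
gate, then $g\sim\bar g$ would imply both $a\sim\bar a$ and $b\sim\bar b$. If
$g$ is an AND gate, then $g\sim\bar g$ would make $[a,b]$ bisimilar to
$[a,\bar b]$ or to $[\bar a,b]$, and so $b\sim\bar b$ or $a\sim\bar a$. In both
cases this contradicts the induction hypothesis.

Conversely, let $R$ consist of the identity, the pairs $(g,\bar g)$ and
$(\bar g,g)$ for all gates that do not fire, and the pairs $([u,v],[u',v'])$ of
one gate with $uRu'$ and $vRv'$. We check that $R$ is a bisimulation. Pairs of
private vertices match by definition. The two vertices of a source that is off
have the same successors. If an OR gate does not fire, then neither predecessor
fires, so its edges match. If an AND gate does not fire, then one predecessor
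does not fire. If this is $a$, we match $[a,b]$ with $[\bar a,b]$, and
$[\bar a,\bar b]$ with $[a,\bar b]$. The case of $b$ is symmetric.
\end{proof}

Hence incremental and decremental bisimulation simulate circuits.

\section{Cores}\label{sec:core}
As in \cite{AM84}, peeling will propagate the signals. Take a circuit in wired
form, and start with a copy of $K_4$, called the \emph{ground}. A \emph{ground
edge} joins a vertex to a ground vertex to which it is not yet adjacent.
\begin{itemize}
\item Each source, gate and splitter becomes a vertex. An AND gate gets one
  ground edge. A source gets one ground edge if it is on and two if it is off.
\item Each wire $e$ becomes a triangle $a_e,p_e,b_e$. The vertex $a_e$ is joined
  to the tail of $e$, and $b_e$ is joined to the head if there is one. The
  vertices $p_e$ and $b_e$ get one ground edge each.
\end{itemize}
A flip inserts one ground edge and deletes another.

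\begin{lemma}\label{lem:core}
The $3$-core consists of the ground and the vertices of all sources, gates,
splitters and wires that do not fire.
\end{lemma}
\begin{proof}
We first show that every vertex of this set has three neighbours in it. A
source has two ground edges and its outgoing wire. An OR gate or a splitter has
its three wires. An AND gate has its ground edge, its outgoing wire and at least
one incoming wire. The vertex $a_e$ has its triangle and the tail of $e$, while
$p_e$ and $b_e$ have the triangle and the ground.

Next we show, by induction on the order of firing, that everything that fires
is outside the core. A source that is on has degree $2$. An OR gate or a
splitter has degree $3$ and a neighbour outside the core. An AND gate has degree
$4$ and two such neighbours. If the tail of $e$ is outside the core, then so is
$a_e$, which has degree $3$. Then so is $p_e$, which has degree $3$, and finally
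$b_e$, which has degree at most $4$.
\end{proof}

Querying $a_o$ for the output wire $o$ shows that the fully dynamic $3$-core
simulates circuits.

\section{From circuits to lower bounds}\label{sec:main}

\subsection{A circuit construction}\label{sec:ram}
The next lemma is a variant of the simulations in \cite{HKO23,Hea23}.

\begin{lemma}\label{lem:ram}
Fix a deterministic program with word length $w=O(\log n)$. Suppose we are given
a memory image with at most $n$ nonzero cells, and $k\le n$ further cells that
hold the input bits $x_1,\ldots,x_k$. In time $\Ot(n)$ we can build a circuit
of size $\Ot(n)$ whose output fires on $x$ if and only if the program accepts
$x$ within $n$ steps.
\end{lemma}
\begin{proof}
We first arrange that nothing is read twice. We then route the reads along
disjoint paths, and finally turn the paths into a circuit.

\emph{Reading once.} Store the memory as a binary trie of depth $w$, whose nodes
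are \emph{records} in an array. A leaf holds a word, an inner node holds two
pointers, and a null pointer stands for a subtree of zeros. The initial trie
contains the paths to the nonzero cells and the input cells, so it has $O(nw)$
records.

A controller keeps the registers, a pointer to the root and a buffer of $w+1$
records. To execute an instruction, it reads the records on the path to the
accessed cell. It then appends $w+1$ new records, from the leaf up, that replace
this path. The old records become unreachable, so none is read again. An
instruction without a memory access uses cell $0$, and after the program halts
the controller idles in the same way.

The run thus consists of $Q=2n(w+1)$ \emph{moves}. We let every move write one
record, at a position fixed in advance, and read exactly one record. A move with
nothing to write writes junk, and a move with nothing to read reads a dummy
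record of its own. Let $a_q$ be the position read by move $q$. The positions
$a_q$ are distinct, and record $a_q$ is initial, a dummy, or written by an
earlier move. Boolean circuits of size polynomial in $w$ compute $a_q$ from the
state of the controller. They also compute the next state and the written record
from the state and the record read. Pad the array to length $2^H=O(nw)$.

\emph{Routes.} For $0\le h\le H$, give each aligned interval $I$ of $2^h$
positions its own $2^h$ \emph{slots}. The moves with $a_q\in I$ occupy the slots
$0,1,2,\ldots$ of $I$ in order of time. There is room because the $a_q$ are
distinct. So move $q$ occupies slot $q$ of the whole array, and also the only
slot of $\{a_q\}$.

For $h\ge1$, connect $I$ to each of its halves $I'$ by a separate butterfly with
nodes $(j,p)$, where $0\le j\le h$ and $p\in[2^h]$. Slot $i$ of $I$ has an edge
to $(0,i)$. For $j<h$, node $(j,p)$ has edges to the two nodes $(j+1,p')$ such
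that $p'$ agrees with $p$ outside bit $j$. For $r<2^{h-1}$, node $(h,r)$ has an
edge to slot $r$ of $I'$. A move that occupies slot $i$ of $I$ and slot $r$ of
$I'$ is routed through the nodes
\[
 \bigl(j,\ 2^j\lfloor i/2^j\rfloor+(r\bmod 2^j)\bigr),\qquad j=0,\ldots,h .
\]
Consider two moves that enter $I'$ and have the same value of
$\lfloor i/2^j\rfloor$. Their slots in $I$ differ by less than $2^j$, so their
slots in $I'$ differ by a nonzero amount less than $2^j$. Hence the routes of
different moves are node-disjoint. The network has $O(2^HH^2)$ nodes, counting
the slots.

\emph{The circuit.} A \emph{bundle} has two gates for each bit of a string. It
\emph{holds} a string if, for every bit, exactly the gate for the value of that
bit fires. It is \emph{blank} if none of its gates fires. Its \emph{presence}
gate is the OR of the two gates of its first bit.

By De Morgan's laws, a Boolean circuit can be turned into an acyclic monotone
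circuit on bundles. We AND each output with the presence gates of all input
bundles, and call the result a \emph{box}. If all inputs of a box hold strings,
its output holds the value of the Boolean circuit. If some input is blank, its
output is blank.

There is a bundle for each record and for the state before each move and after
the last move. Each network node has a forward bundle and a backward bundle.
Each slot of an interval with $h\ge1$ also has a counter bundle. They are
connected as follows.
\begin{itemize}
\item The first state and the initial and dummy records are made of constants
  and the sources of the input variables.
\item For $q<Q$, a box computes the forward bundle $a_q$ of slot $q$ of the
  whole array from state $q$. Another box computes state $q+1$ and the written
  record from state $q$ and the backward bundle of that slot. The remaining
  slots of the whole array have blank forward bundles.
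\item The counter of slot $i$ of $I$ records how many of the slots before $i$
  go to each half of $I$. For $i=0$ it is constant. From this counter and the
  forward bundle $a$, a box computes the next counter and the \emph{message}
  $(a,r)$, where $r$ is the slot to be taken in the half that contains $a$. The
  message of a butterfly node is its forward bundle.
\item Each edge has a \emph{selector} gate, which fires when the message at its
  tail chooses that edge. For an edge leaving a slot, this is the gate for the
  appropriate value of bit $h-1$ of $a$. For an edge leaving $(j,p)$ with $j<h$,
  it is the gate for the appropriate value of bit $j$ of $r$. For $j=h$ it is
  the presence gate.
\item Every other forward bundle is the OR, over the incoming edges, of the
  selector ANDed with the message at the tail. The part $r$ is dropped on
  entering a slot.
\item The backward bundle of the slot of $\{a\}$ is the bundle of record $a$.
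  Every other backward bundle is the OR, over the outgoing edges, of the
  selector ANDed with the backward bundle at the head.
\end{itemize}
The output is the gate that says that the last state is accepting. The size and
the construction time are $\Ot(n)$.

\emph{Correctness.} Define the \emph{intended} values as follows. States and
records hold their values in the real run. A node on the route of move $q$ holds
the data of that move in its forward bundle, and record $a_q$ in its backward
bundle. A counter holds the true counts if all earlier slots of its interval are
occupied. All other bundles are blank, except that the backward bundle of the
slot of $\{a\}$ always holds record $a$. The remaining gates take the values
that these bundles determine.

The routes are disjoint, and the occupied slots of each interval form a prefix.
Therefore the intended values satisfy the equation of every gate. By minimality,
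only gates whose intended value is true can fire.

Conversely, we show by induction on $q$ that state $q$, the records written
before move $q$, and the bundles on the routes of all earlier moves attain their
intended values. Given this for $q$, the position $a_q$ is computed. It travels
along its whole route, because each counter on the way depends only on slots
occupied by earlier moves. Record $a_q$ already has its value, so it travels
back along the same selectors. This yields state $q+1$ and the record written by
move $q$. In particular, the last state attains its true value.
\end{proof}

\subsection{Snapshots}
A \emph{description of size $n$} of a function $f$ is a deterministic program
together with a memory image of $O(n)$ nonzero cells, such that the program
computes $f(x)$ in $O(n)$ steps for every input $x$. Only a constant number of
different programs will occur. Our goal is the following theorem.

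\begin{theorem}\label{thm:speed}
Let $c\ge2$ and $K\ge1$ be integers, let $0<\eps\le1$ be rational, and put
$\sigma=\eps/(24K)$. Suppose that some problem that simulates circuits has an
algorithm with parameters $(c,\sigma,\eps)$. Then the following task can be
solved in randomized time $O(N^{2c+1})$. We are given a description of size $N$
of a function $f\colon\{0,1\}^k\to\{0,1\}^k$ with $k\le K\log N$, and a string
$x$ such that $x,f(x),f(f(x)),\ldots$ reaches a fixed point. We must find this
fixed point.
\end{theorem}

The exponent of the running time does not depend on $K$. We may assume that $N$
is large. Put
\[
 \ell=\lfloor(\eps/2)\log N\rfloor,\qquad d=\lceil k/\ell\rceil\le 4K/\eps,
 \qquad s=d\ell,\qquad n_i=\bigl\lceil N^{(1+2\sigma)^i}\bigr\rceil .
\]
Thus $d$ is bounded by a constant and $s=\Theta(\log N)$. Since
$(1+2\sigma)^{2d}\le e^{4\sigma d}\le e^{2/3}<2$, we have $N\le n_i\le N^2$ for
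all $i\le2d$.

All functions below map $h$ blocks of $\ell$ bits, for some $1\le h\le d$, to
$s+1$ bits. We pad the given $f$ to $s$ bits in such a way that the added bits
are left unchanged.

\begin{lemma}\label{lem:eval}
Suppose we are given a description of size $n$ of a function $g$, where
$N\le n\le N^2$. In expected time $\Ot(n^c)$ we can set up a randomized
\emph{evaluator} that answers $n$ successive requests for values of $g$, using
space $\Ot(n^{1+\sigma})$. On every fixed sequence of requests, its expected
total time is at most $T=\Ot(n^{2-\eps})$, and each answer is wrong with
probability at most $2^{-3s}$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:ram} to the program that takes $x$ and an index $j$,
computes $g(x)$, and accepts if bit $j$ of the result is $1$. The circuit has
size $\Ot(n)$ and $O(s)$ variables. Give each variable the budget $(s+1)n$ in
Definition~\ref{def:sim}. The resulting instance has size $m=\Ot(n)$.

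A request is answered by $s+1$ phases, one for each $j$. A phase flips the
variables to the required values and makes one query. All requests together use
$O(m)$ operations, and these do not depend on earlier answers. We run $\Theta(s)$
independent copies of the dynamic algorithm and take the majority in each phase.
The error bound then follows from a Chernoff bound.
\end{proof}

The program of the evaluator consists of the dynamic algorithm and this driver.
It does not depend on $g$, which enters only through the memory.

Put $\tau=\lceil2T/n\rceil=\Ot(n^{1-\eps})$. A \emph{snapshot} for $g$ consists
of the state of an evaluator before one of its $n$ requests, together with
$\tau$ words. The snapshot \emph{covers} $x$ if the evaluator, started from this
state and using these words as its random words, answers the request $x$ within
$\tau$ steps. The snapshot is \emph{sound} if the answer is $g(x)$ for every $x$
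that it covers. We can try a snapshot on $x$ in time $O(\tau)$ and leave it
unchanged, by logging the writes and rolling them back.

\begin{lemma}\label{lem:snap}
Let $U$ be a nonempty set of inputs. Choose $j\in[n]$ uniformly. Give a fresh
evaluator $j$ independent uniform requests from $U$, and form a snapshot from
its state and $\tau$ fresh random words. Then the expected fraction of $U$ that
the snapshot does not cover is at most $1/2$. The snapshot is sound with
probability at least $1-2^{-2s}$.
\end{lemma}
\begin{proof}
Extend the requests to $n$ independent uniform elements $x_0,\ldots,x_{n-1}$ of
$U$, and let $t_i$ be the time spent on $x_i$. The request $x_j$ is independent
of the state before it, and the fresh words have the same distribution as the
evaluator's own. So the expected uncovered fraction equals
\[
 \Pr[t_j>\tau]\ \le\ \frac{\mathbb{E}[t_j]}{\tau}
 \ =\ \frac{\mathbb{E}\bigl[\sum_i t_i\bigr]}{n\tau}\ \le\ \frac{T}{n\tau}\ \le\ \frac12 .
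\]
For soundness, fix $j$ and the first $j$ requests. For each of the at most $2^s$
inputs $x$, Lemma~\ref{lem:eval} bounds the probability of a wrong answer to the
next request $x$ by $2^{-3s}$. A union bound finishes the proof.
\end{proof}

A \emph{cover} of $g$ is a list of at most $2s$ sound snapshots that together
cover every input. Given a cover, we can compute any value of $g$
deterministically in time $O(s\tau)$. This is polynomially faster than running
the description, and we spend the saving on evaluating $g$ many times.

\begin{lemma}\label{lem:next}
Let $i<2d$, let $g$ have a description of size $n_i$, and let $\Sigma$ be a list
of at most $2s$ snapshots for $g$. From $\Sigma$ we obtain descriptions of size
$n_{i+1}$ of the following functions, where $z$ ranges over $\{0,1\}^\ell$:
\begin{enumerate}
\item[(a)] $y\mapsto|\{z:\text{no snapshot in $\Sigma$ covers }yz\}|$.
\item[(b)] $y\mapsto\sum_z g(yz)$, if $\Sigma$ is a cover and the sums are less
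  than $2^{s+1}$.
\item[(c)] The $2^\ell$-fold iterate of $g$, if $\Sigma$ is a cover and $g$ maps
  $\{0,1\}^s$ to itself.
\end{enumerate}
\end{lemma}
\begin{proof}
The memory image consists of the snapshots, stored in disjoint address ranges.
It has $\Ot(n_i^{1+\sigma})=O(n_{i+1})$ nonzero cells. In each case the program
tries all snapshots on $2^\ell$ inputs. This takes time
$O(2^\ell s\tau)\le N^{\eps/2}\cdot\Ot(n_i^{1-\eps})=O(n_i)$.
\end{proof}

\subsection{Finding a cover}
Lemma~\ref{lem:snap} halves the uncovered set in expectation, provided that we
can sample from it. There may be about $N^K$ inputs, so we cannot list them.
Instead we count the uncovered inputs with each prefix. These counts are
functions of fewer blocks, and we speed them up recursively.

The procedure $\Cover(g,i,h)$ takes a function $g$ of $h$ blocks with a
description of size $n_i$, where $i+h\le2d$. It starts with the empty list
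$\Sigma$ and performs at most $2s$ rounds. In each round, let $U$ be the set of
inputs not covered by $\Sigma$. For $0\le j<h$, let $g_j(y)$ be the number of
elements of $U$ that begin with the string $y$ of $h-j$ blocks. In particular,
$g_0$ can be evaluated by trying the snapshots in $\Sigma$. The round proceeds
as follows.
\begin{enumerate}
\item For $j=1,\ldots,h-1$, obtain a description of $g_j$ of size $n_{i+j}$, and
  call $\Cover(g_j,i+j,h-j)$. For $j=1$ the description comes from
  Lemma~\ref{lem:next}(a). For $j>1$ it comes from Lemma~\ref{lem:next}(b),
  applied to the cover of $g_{j-1}$.
\item Compute $|U|=\sum_z g_{h-1}(z)$. If $U$ is empty, return $\Sigma$.
\item Add a snapshot to $\Sigma$ as in Lemma~\ref{lem:snap}. Draw each sample
  from $U$ one block at a time: if the current prefix $y$ has $h-j-1$ blocks,
  append $z$ with probability proportional to $g_j(yz)$.
\end{enumerate}
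After the last round the procedure returns $\Sigma$. A call \emph{fails} if its
result is not a cover.

\begin{lemma}\label{lem:cover}
With probability $1-o(1)$, neither $\Cover(g,i,h)$ nor any of its recursive
calls fails. The expected time spent until the procedure ends or some call fails
is $\Ot(N^{2c})$.
\end{lemma}
\begin{proof}
Let $A(h)$ be the largest possible number of calls, the first one included. Then
$A(h)\le1+2s\sum_{j<h}A(j)$, which gives $A(h)\le(2s+1)^{h-1}$. This is
polylogarithmic in $N$, because $h\le d$.

Consider one call that is given a valid description. In a round whose recursive
calls succeed, the values of the $g_j$ are exact. The probabilities in step~3
then telescope, so the samples are independent and uniform on $U$. Let $X_r$ be
the number of uncovered inputs after round $r$. We set $X_r=0$ if the call has
already returned in step~2 or one of its recursive calls has failed.
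Lemma~\ref{lem:snap} gives $\mathbb{E}[X_r]\le\mathbb{E}[X_{r-1}]/2$, and
$X_0\le2^s$. Hence $\Pr[X_{2s}>0]\le2^{-s}$.

The probability that the call adds an unsound snapshot is at most
$2s\cdot2^{-2s}\le2^{-s}$. So the probability that this call is the first to
fail is at most $2^{1-s}$. Since $s=\Theta(\log N)$, a union bound over all calls
gives the first claim.

It remains to bound the time of a round, without its recursive calls. One sample
needs $h2^\ell$ evaluations of the functions $g_j$. As in Lemma~\ref{lem:next},
these take time $O(N^2)$. The random choices are made exactly, by rejection, in
expected constant time each. There are at most $N^2$ samples. Setting up and
running the evaluator takes expected time $\Ot(N^{2c}+N^4)$. As $c\ge2$, a round
takes expected time $\Ot(N^{2c})$, and there are polylogarithmically many
rounds.
\end{proof}

\subsection{The lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
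Let $f_i$ be the $2^{i\ell}$-fold iterate of $f$, so that $f_0=f$ has a
description of size $n_0=N$. For $i=0,\ldots,d-1$, call $\Cover(f_i,i,d)$ and
apply Lemma~\ref{lem:next}(c) to obtain a description of $f_{i+1}$ of size
$n_{i+1}$. Then run the description of $f_d$ on $x$. The orbit of $x$ reaches
its fixed point within $2^k\le2^{d\ell}$ steps, so $f_d(x)$ is that fixed point.

By Lemma~\ref{lem:cover}, no call fails with probability $1-o(1)$. We stop the
algorithm after $N^{2c+1}$ steps. By Markov's inequality, this adds only $o(1)$
to the error probability.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:dfs}, \ref{thm:bisim} and \ref{thm:core}]
All the problems simulate circuits, by Sections~\ref{sec:dfs}--\ref{sec:core}.
We may assume that $c\ge2$ is an integer. We first choose $K$, depending only on
$c$, such that the conclusion of Theorem~\ref{thm:speed} contradicts
Conjecture~\ref{conj}.

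Suppose that the first or the third item holds. Then some language in
logarithmic space cannot be decided in time $O(n^{2c+1})$. For a suitable $K$,
the configurations of its machine have at most $K\log n$ bits. Let $f$ perform
one step of the machine and fix the halting configurations. The input string
gives a description of $f$ of size $N=n$. The fixed point reached from the
initial configuration decides the language, which is a contradiction.

Suppose that the second item holds, with constant $\delta$. Given a Boolean
circuit with $t$ inputs and $p(t)$ gates, put
$N=\lceil2^{\delta t/(2c+2)}\rceil$. Let $f$ act on an assignment and two flags.
It evaluates the Boolean circuit and moves to the next assignment, and it stays
fixed once a satisfying assignment is found or all assignments have been tried.
For large $t$ this function has a description of size $N$. It acts on
$t+2\le K\log N$ bits, where $K=\lceil3(2c+2)/\delta\rceil$. Satisfiability is
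then decided in time $O(N^{2c+1})=O(2^{\delta t})$, which is a contradiction.

Now put $\kappa=1/(48K)$. Suppose that an algorithm has parameters
$(c,\kappa\eps,\eps)$, and choose a rational $\eps'\in[\eps/2,\eps]$. The
algorithm also has parameters $(c,\eps'/(24K),\eps')$, so
Theorem~\ref{thm:speed} applies and contradicts the conjecture.
\end{proof}

\subsection{Completeness}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Divide the updates into epochs of length $n$. For one epoch, consider the
following deterministic program. Its memory image contains the array as it was
at the start of the epoch, and enough random words for $O(\log n)$ runs of the
static algorithm. Its input consists of an index $j$ and $n$ fields of
$O(\log n)$ bits. Each field is either zero or encodes one update. The program
applies the encoded updates in order, computes $F$ by a majority vote over the
runs, and accepts if bit $j$ of the result is $1$.

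Lemma~\ref{lem:ram} gives a circuit of size $n^{1+o(1)}$ for this program. Give
each bit of a field the budget $1$, and each bit of $j$ the budget $O(n\log n)$.
The instance of Definition~\ref{def:sim} then has size $m=n^{1+o(1)}$. To process
the $i$th update of the epoch, we write it into the $i$th field and query all
values of $j$. We use $O(\log n)$ independent copies of the dynamic algorithm and
take majorities.

The operations do not depend on the random choices of the dynamic algorithm, and
the updates do not depend on the stored random words. So against an oblivious
adversary each answer is correct with high probability. An epoch makes $O(m)$
operations and takes expected time $\Ot(m^{2-\eps})=n^{2-\eps+o(1)}$, including
the construction of its instance. Dividing by $n$ gives the amortized bound.
\end{proof}

\end{document}
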